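\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\Sp}{Sp}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\sM}{\mathscr M}
\newcommand{\sJ}{\mathscr J}

\title{Abelian schemes over moduli spaces of curves and their covers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

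\begin{abstract}
We show that every abelian scheme over the moduli stack $\sM_{g,n}$ over $\Z$, with $g\geq 1$, is a power of the universal Jacobian. We also prove a converse to the higher Prym construction. Let $H$ be a finite group and let $g$ be large. Up to isogeny, finite \'etale base change and constant factors, every semistable abelian scheme over a moduli space of $H$-covers of genus $g$ curves is a factor of a power of the Jacobian of the cover. No bound on the dimension of the abelian scheme is assumed. This answers a question of McMullen over $\Z$, and for semistable families over $\C$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The Jacobian turns a family of curves into a family of abelian varieties. So does the Prym variety of a double cover, and more generally any factor of the Jacobian of a Galois cover with group $H$. The monodromy representations of these families are the higher Prym representations. Landesman, Litt and Sawin \cite{LLS} determined their connected monodromy groups when the genus $g$ of the base curve is large in terms of $H$.

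One would like to know whether there is any other way to attach an abelian variety to a curve. McMullen asked whether every period map $\sM_g\to\mathscr A_h$ comes from a covering construction; see \cite[\S1.3]{Morris}. The classifications of period maps in \cite{Farb, Servan, Zhong, Morris} require $h$ to be at most a small multiple of $g$. Here we allow $h$ to be arbitrary. Over $\Z$ we obtain a complete answer. Over $\C$ we obtain an answer for families with semistable reduction along a single boundary divisor.

\subsection{Statement of results}
Write $\sM_{g,n,\Z}$ for the moduli stack of smooth $n$-pointed curves of genus $g$ over $\Z$, and $\sJ$ for its universal Jacobian.

\begin{theorem}\label{thm:integral}
Let $g\geq 1$ and $2g-2+n>0$. Every abelian scheme over $\sM_{g,n,\Z}$ is isomorphic to $\sJ^k$ for some $k\geq 0$.
\end{theorem}

\begin{corollary}\label{cor:maps}
Let $g$ and $n$ be as in Theorem \ref{thm:integral}.
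\begin{enumerate}
\item The morphisms $\sM_{g,n,\Z}\to\mathscr A_{h,\Z}$ are the maps $C\mapsto \operatorname{Jac}(C)\otimes\Lambda$, where $\Lambda$ is a positive definite unimodular lattice of rank $h/g$.
\item Every smooth proper family of connected curves of positive genus over $\sM_{g,n,\Z}$ has the same geometric fibers as the universal curve.
\end{enumerate}
\end{corollary}

Both statements are proved in \S\ref{sec:integral}.

For covers we follow the notation of \cite{LLS}. Let $\Sigma_{g,n}$ be a surface of genus $g$ with $n$ punctures and a base point $x$. A surjection $\varphi:\pi_1(\Sigma_{g,n},x)\twoheadrightarrow H$ onto a finite group defines a branched cover $\Sigma_{g'}\to\Sigma_g$. Let $\Mod_\varphi$ be the stabilizer of $\varphi$ in the pure mapping class group $\Mod_{g,n+1}$. It is the fundamental group of a finite \'etale cover $\sM_\varphi$ of the complex stack $\sM_{g,n+1}$. This cover carries a family of curves of genus $g'$, whose Jacobian we call $\sJ_\varphi$.

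\begin{definition}\label{def:split}
A nonseparating simple closed curve $a\subset\Sigma_{g,n}-\{x\}$ is \emph{split} if the cover is trivial over $a$ and connected over the complement of $a$. An abelian scheme $A$ over $\sM_\varphi$ is \emph{semistable along the split divisor} if the Dehn twist about a split curve acts unipotently on $H_1(A,\Q)$.
\end{definition}

Pinching a split curve gives an irreducible cover of an irreducible nodal curve, \'etale over the node. These covers make up the boundary divisor in question, and $\sJ_\varphi$ is semistable along it.

Our genus bounds involve the following constant. Let $\kappa(H)\geq 1$ be the least integer such that every $H$-cover, connected or not, of a compact surface of genus $\kappa(H)$ with one boundary component is trivial over some embedded one-holed torus. We always have $\kappa(H)\leq 2|H|$, by Lemma \ref{lem:handle}.

\begin{theorem}\label{thm:covers}
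Let $A$ be an abelian scheme over $\sM_\varphi$, of any dimension, which is semistable along the split divisor.
\begin{enumerate}
\item If $g\geq 4\kappa(H)+2$, then $A$ is isogenous to a product $A_1\times A_2$ with the following properties. After a finite \'etale base change, $A_1$ is an isogeny factor of a power of $\sJ_\varphi$. The twists about split curves act trivially on $H_1(A_2,\Q)$.
\item If $g\geq 6\kappa(H)+3n+6$, then $A_2$ is isotrivial.
\end{enumerate}
\end{theorem}

The proof is completed in \S\ref{sec:covers}.

Semistability is again automatic over $\Z$. Take $n=0$. As in \cite{GLLM}, call $\varphi$ \emph{redundant} if it factors through the free fundamental group of a handlebody bounded by $\Sigma_g$, in such a way that $g-1$ of the $g$ standard generators already generate $H$. The last condition always holds when $g>\log_2|H|$. Consider the stack over $\Z$ of connected \'etale $H$-covers of genus $g$ curves with a marked point upstairs. Let $\sM_{\varphi,\Z}$ be the connected component whose complex fiber contains $\sM_\varphi$.

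\begin{theorem}\label{thm:integral-covers}
Suppose $n=0$, $\varphi$ is redundant, and $g\geq 6\kappa(H)+6$. Let $A$ be any abelian scheme over $\sM_{\varphi,\Z}$. Over a finite \'etale cover of $\sM_\varphi$, it is isogenous to the product of a constant abelian variety and a factor of a power of $\sJ_\varphi$.
\end{theorem}

This is also proved in \S\ref{sec:integral}.

\begin{remark}
Theorem \ref{thm:integral} fails over $\Z[1/2]$ for $g\geq 2$. Indeed, the product of the Prym varieties of all connected \'etale double covers of a curve is an abelian scheme over $\sM_{g,\Z[1/2]}$. The same example, with $H$ trivial, shows that Theorem \ref{thm:covers} needs its semistability hypothesis.
\end{remark}

\begin{remark}
We do not settle McMullen's question over $\C$ without a hypothesis at the boundary. Any abelian scheme becomes semistable over some finite cover of $\sM_g$, but that cover need not be of the kind treated in Theorem \ref{thm:covers}. Nor do we make progress on the arithmeticity question of \cite{LLS}.
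\end{remark}

\subsection{Previous work}
Farb \cite{Farb} proved that for $g\geq 3$ the period map is the only nonconstant holomorphic map $\sM_{g,n}\to\mathscr A_h$ with $h\leq g$. Morris \cite{Morris} extended the classification to $h\leq 2g-1$. Serv\'an \cite{Servan} and Zhong \cite{Zhong} proved analogues for certain finite covers of moduli space. These results rest on classifications of representations of $\Mod_{g,n}$ of small dimension, for which see \cite{KSZZ, Brevidelli, KimWan}.

The closest earlier work is that of Brevidelli \cite{Brevidelli}; see also \cite[Theorem 2.4]{KimWan}. For $g\geq 3$ and at most one boundary component, he describes the representations of the full mapping class group in which $(T_a-1)(T_b-1)=0$ for disjoint nonseparating curves $a,b$. In that range Proposition \ref{prop:trivial} is due to him, and we include a short proof only to cover all $g$ and $n$. Theorem \ref{thm:quadratic} extends this classification, for semisimple representations, to $\Mod_\varphi$.

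The pigeonhole argument producing trivial handles is that of Dunfield and Thurston \cite{DT}. Complexes of such handles were studied in much greater depth by Putman \cite{Putman}. Unipotent elements attached to trivial handles are the source of the arithmeticity theorems of Looijenga \cite{Looijenga} and of Grunewald, Larsen, Lubotzky and Malestein \cite{GLLM}. Finally, Theorem \ref{thm:integral} uses the theorem of Fontaine \cite{Fontaine} and Abrashkin \cite{Abrashkin} that there is no nonzero abelian scheme over $\Z$.

\subsection{Ideas of the proof}

\subsubsection{Finding the cover inside the representation}
Let $W=H_1(A,\Q)$. Semistability forces $(T_a-1)(T_{a'}-1)=0$ on $W$ for disjoint split curves. Cut the surface along a split curve, and push one of the new boundary circles around loops that lift to the cover. These pushes act on $W$ by block unipotent matrices, one of whose blocks gives a linear map from the homology of the cover to $W$. We enlarge the image of this map by one handle, and show that the result is invariant under all twists about split curves. Carrying this out in $H_1(\Sigma_{g'},\Q)\oplus W$ produces the graph of the homomorphism we want.

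\subsubsection{The part with good reduction}
The monodromy of $A_2$ factors through the quotient of $\Mod_\varphi$ by the twists about split curves. We find two disjoint subsurfaces, each of which accounts for a finite index subgroup of this quotient. The quotient is therefore virtually abelian.

\subsubsection{Working over $\Z$}
By Abhyankar's lemma, good reduction at $p$ forces the eigenvalues of the monodromy around a horizontal boundary divisor to have order prime to $p$. Good reduction at every prime thus gives semistability.

\section{Notation and preliminaries on moduli}\label{sec:prelim}

\subsection{Notation}
Curves are simple and closed, and curves and subsurfaces are taken up to isotopy. For a subsurface $R$, we write $\Mod(R)$ for the group of mapping classes supported in $R$. A \emph{block} is a compact connected subsurface with one boundary component and no punctures. A \emph{handle} is a block of genus one. Representations are finite-dimensional and over $\Q$. We write $T_c$ for the Dehn twist about $c$, and $N_c=T_c-1$ in any representation. The sign of the intersection form is chosen so that $N_cv=\langle v,c\rangle c$ on homology.

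We use two standard generating sets \cite[\S4.4]{FM}, \cite{LP}.
\begin{enumerate}
\item[(G1)] For $g\geq 1$, the group $\Mod_{g,n}$ is generated by twists about nonseparating curves $a_i,b_i$ for $1\leq i\leq g$, curves $c_i$ for $1\leq i<g$, and curves $e_j$ parallel to $a_1$ across punctures. The only intersections are that $a_i$ meets $b_i$, that $c_i$ meets $b_i$ and $b_{i+1}$, and that $e_j$ meets $b_1$, each exactly once.
\item[(G2)] A block of genus $k\geq 2$ is a neighborhood of a chain of curves $c_1,\dots,c_{2k}$. Its mapping class group is generated by the twists about these and about one boundary component $c_0$ of a neighborhood of $c_1\cup c_2\cup c_3$. The curve $c_0$ meets $c_4$ once and is disjoint from the others.
\end{enumerate}

\subsection{Monodromy of abelian schemes}
Let $\sM$ be a connected finite \'etale cover of a complex moduli stack of pointed curves, with fundamental group $\Gamma$. For an abelian scheme $A$ over $\sM$, we regard the homology $H_1(A,\Q)$ of a fiber as a representation of $\Gamma$. By \cite[\S4.2 and 4.4.3]{Deligne}, this representation and its connected monodromy group are semisimple, and morphisms of abelian schemes correspond to morphisms of integral variations of Hodge structure. These facts pass to $\sM$ from a finite \'etale cover by a scheme. By Clifford's theorem, $H_1(A,\Q)$ is also semisimple under every normal subgroup of $\Gamma$.

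\begin{lemma}\label{lem:square}
Let $a,a'$ be disjoint or equal curves whose twists lie in $\Gamma$ and act unipotently on $H_1(A,\Q)$. Then $N_aN_{a'}=0$.
\end{lemma}

\begin{proof}
Each of $T_a$, $T_{a'}$ and $T_aT_{a'}$ is unipotent, and is the monodromy around a holomorphic punctured disk in $\sM$. By the monodromy theorem in weight one \cite{Schmid}, each has a logarithm of square zero. So $N_a^2=N_{a'}^2=(N_a+N_{a'})^2=0$, and the two operators commute.
\end{proof}

\begin{lemma}\label{lem:hodge}
Let $J$ and $A$ be abelian schemes over $\sM$, and put $M=H_1(J,\Q)$ and $W=H_1(A,\Q)$. Let $\Gamma^+$ be a normal subgroup of $\Gamma$ generated by elements acting unipotently on $M\oplus W$. Suppose that $M^{\Gamma^+}=0$, and that every nontrivial irreducible $\Gamma^+$-summand of $W$ embeds in $M$.

Then $\Hom_{\Gamma^+}(M,W)$ is a variation of Hodge structure of type $(0,0)$. Moreover $A$ is isogenous to $A_1\times A_2$, where $H_1(A_2,\Q)=W^{\Gamma^+}$ and $A_1$ is an isogeny factor of a power of $J$ after a finite \'etale base change.
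\end{lemma}

\begin{proof}
The Zariski closure of $\Gamma^+$ in $\operatorname{GL}(M\oplus W)$ is connected and normal in the connected monodromy group, so it is a product of simple factors. The connected monodromy group is normal in the generic Mumford--Tate group \cite[Theorem 1]{Andre}. The latter is connected, so it normalizes each simple factor. Hence $W^{\Gamma^+}$, its unique $\Gamma^+$-stable complement $W'$, and $E=\Hom_{\Gamma^+}(M,W)$ are subvariations of Hodge structure.

Suppose $f\in E_\C$ has type $(-1,1)$ at some point. Its image is $\Gamma^+$-stable and lies in $W^{-1,0}$, where the Hermitian form of a polarization is definite. Unipotent isometries of a definite space are trivial, so $\Gamma^+$ acts trivially on the image. Since $M$ has no trivial summand, $f=0$. Thus $E$ has type $(0,0)$. It carries an invariant lattice and a definite polarization, so its monodromy is finite. By hypothesis the evaluation map $M\otimes E\to W'$ is surjective, and the lemma follows.
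\end{proof}

\section{Split curves and split handles}\label{sec:split}

Fix $\varphi$. Put $S=\Sigma_{g,n}-\{x\}$, $\Gamma=\Mod_\varphi$ and $\kappa=\kappa(H)$. The group $\Gamma$ consists of the mapping classes with a lift to the cover fixing the fiber over $x$ pointwise. Through these lifts it acts on
\[ M=H_1(\Sigma_{g'},\Q)=H_1(\sJ_\varphi,\Q). \]
Let $\Gamma^+$ be the normal subgroup of $\Gamma$ generated by the twists about split curves.

A block in $S$ is \emph{split} if the cover is trivial over it. Joining two disjoint split blocks by an arc gives a split block. Every nonseparating curve in a split block $R$ is split, so $\Mod(R)\subset\Gamma^+$.

\subsection{Pushing a foot}
Let $a$ be a nonseparating curve over which the cover is trivial. Cutting along $a$ creates two boundary circles $a^+$ and $a^-$, which we call \emph{feet}. Let $S_a$ be the surface obtained by capping $a^+$ with a disk. The cover extends to $S_a$. By \cite[\S4.2.5]{FM}, the kernel of the capping homomorphism consists of the maps that push the disk around framed loops in $S_a$. Let $P_a$ be its image in $\Mod_{g,n+1}$. Rotating the disk in place gives the powers of $T_a$.

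Lift the isotopy defining a push to the cover of $S_a$. One sees that the push along $\gamma$ alters the cover of $S$ only by changing the gluing along $a$ by the monodromy of $\gamma$. In particular, if $a$ is split, then
\[ \Pi_a:=P_a\cap\Gamma \]
consists of the pushes along framed loops whose class lies in $K_a=\ker(\pi_1(S_a)\to H)$. Here the base point is in the disk. Everything we say applies equally to the other foot.

\begin{lemma}\label{lem:handle}
Let $a$ be a nonseparating curve in a connected surface $R$ carrying an $H$-cover. Suppose that the cover is trivial over $a$, and that $\pi_1(R-a)$ and $\pi_1(R)$ have the same image in $H$. Then $a$ lies in a split handle of $R$. Consequently every split curve lies in a split handle, and $\kappa\leq 2|H|$.
\end{lemma}

\begin{proof}
Choose a curve $b$ meeting $a$ once. Pushing $a^+$ multiplies the monodromy of $b$ by an arbitrary element of the image of $\pi_1(R-a)$, so we can make it trivial. A neighborhood of $a\cup b$ is then split.

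Now let $R$ be a block of genus $2|H|$, written as a boundary sum of handles. At most $\log_2|H|$ of the handles suffice to generate the image of $\pi_1(R)$, and these span a block $R_1$. The complement of $R_1$ contains a block $R_2$ of genus $|H|$. Take standard generators $\alpha_i,\beta_i$ of $\pi_1(R_2)$, arranged so that each product $\alpha_{i+1}\cdots\alpha_j$ is represented by a nonseparating curve. Two of the $|H|+1$ products $\alpha_1\cdots\alpha_i$, for $0\leq i\leq|H|$, have the same image in $H$. This gives a curve $a\subset R_2$ to which the first statement applies.
\end{proof}

\begin{lemma}\label{lem:connected}
Suppose $g\geq 2k\kappa+2$. The graph whose vertices are the split blocks of genus $k$, with an edge between disjoint blocks, is connected. The group $\Gamma^+$ acts transitively on its vertices.
\end{lemma}

\begin{proof}
Put $m=k\kappa$, and first consider the analogous graph of all blocks of genus $m$. In the notation of (G1), let $B$ be a neighborhood of the chain $a_2,b_2,c_2,\dots,c_m,b_{m+1}$. Define $B'$ in the same way using the indices $m+3,\dots,2m+2$. These blocks are disjoint, and each generator fixes one of them. The mapping class group is transitive on blocks of genus $m$, so this graph is connected.

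Every split block of genus $k$ lies in a block of genus $m$. Every block of genus $m$ contains $k$ disjoint split handles, hence a split block of genus $k$. This gives the first assertion. Two disjoint split blocks of genus $k$ are exchanged by a mapping class of a split block containing both, which gives the second.
\end{proof}

The same proof works inside any connected subsurface of genus at least $2k\kappa+2$, and uses only twists supported there.

\begin{lemma}\label{lem:push}
Suppose $g\geq\kappa+1$, and let $a$ be split. Then $\Pi_a$ is generated by $T_a$ and elements $T_cT_{c'}^{-1}$, where $a,c,c'$ are nonseparating curves bounding a pair of pants in a split block of genus two. In particular $\Pi_a\subset\Gamma^+$.
\end{lemma}

\begin{proof}
Call an element of $K_a$ \emph{elementary} if it follows an embedded arc to a split handle $h'$ disjoint from the disk, goes once around a nonseparating curve of $h'$, and returns. Inner automorphisms of $\pi_1(S_a)$ are induced by pushing the disk, so conjugates of elementary elements are elementary.

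We claim that the elementary elements generate $K_a$. Fix one such $h'$, which exists since $g-1\geq\kappa$. Write $\pi_1(S_a)=\langle\alpha,\beta\rangle*F$, where $\alpha,\beta$ are elementary generators of $\pi_1(h')$. Then $K_a$ is generated by $K_a\cap F$ and the conjugates of $\alpha$ and $\beta$. For $\gamma\in K_a\cap F$, push a foot of $\alpha$ along $\gamma$. This preserves the cover, so it takes $\beta$ to an elementary element. Modulo conjugates of $\alpha$, that element is the product of $\beta$ and $\gamma^{\pm1}$. The claim follows.

Up to a power of $T_a$, the push along an elementary element is $(T_cT_{c'}^{-1})^{\pm 1}$, where $c\subset h'$ and $c'$ is the band sum of $a^+$ and $c$ along the arc. By Lemma \ref{lem:handle} there is a curve $b\subset S-h'$ with trivial monodromy meeting $a$ once. Wherever $b$ crosses the arc, reroute it around $h'$. This does not change its monodromy, because $h'$ is split. A neighborhood of $a$, $b$, the arc and $h'$ is the required block.
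\end{proof}

\section{Quadratic representations}\label{sec:quadratic}

\begin{definition}
A representation $W$ of $\Gamma^+$ is \emph{quadratic} if it is semisimple and $N_aN_{a'}=0$ whenever $a$ and $a'$ are disjoint or equal split curves.
\end{definition}

Sums, summands and duals of quadratic representations are quadratic. By \S\ref{sec:prelim}, $M$ is quadratic. The aim of this section is the following converse.

\begin{theorem}\label{thm:quadratic}
Suppose $g\geq 4\kappa+2$. Then $M^{\Gamma^+}=0$, and every nontrivial irreducible quadratic representation of $\Gamma^+$ embeds in $M$.
\end{theorem}

We repeatedly use one consequence of semisimplicity: an invariant vector lying in the span of the vectors $fw-w$, with $f$ in the group, is zero.

\subsection{Trees of curves}

\begin{lemma}\label{lem:tree}
Let $c_1,\dots,c_r$ be oriented curves meeting pairwise at most once, whose intersection graph is a tree. Suppose their twists act on $W$, and that $N_iN_j=0$ whenever $c_i$ and $c_j$ are disjoint or equal, where $N_i=N_{c_i}$. Suppose also that $\im N_i\cap\im N_j=0$ whenever $c_i$ and $c_j$ cross.

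Then there are a vector space $E$ and isomorphisms $\iota_i:E\to\im N_i$ with
\[ N_j\iota_i=\langle c_i,c_j\rangle\iota_j\qquad\text{for all }i,j. \]
\end{lemma}

\begin{proof}
If $c_i$ and $c_j$ cross, the braid relation expands to
\[ N_i+N_iN_jN_i=N_j+N_jN_iN_j. \]
The image of this operator lies in $\im N_i\cap\im N_j$, so it vanishes. Thus $N_j:\im N_i\to\im N_j$ is an isomorphism with inverse $-N_i$. Take $E=\im N_1$ and $\iota_1=\operatorname{id}$. Moving away from $c_1$ in the tree, define $\iota_j=\langle c_i,c_j\rangle N_j\iota_i$. The formula then holds in both directions along each edge. For other pairs both sides vanish.
\end{proof}

In this situation, give $\Q^r$ the alternating form $\langle c_i,c_j\rangle$, and let the twists act on it by the corresponding transvections. The $\iota_i$ define an equivariant surjection
\begin{equation}\label{eq:iota}
\iota:\Q^r\otimes E\longrightarrow\textstyle\sum_i\im N_i .
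\end{equation}
If $z$ is in the radical of the form, then $\iota(z\otimes E)$ is fixed by all $r$ twists.

\begin{proposition}\label{prop:trivial}
Let $g\geq 1$. Let $W$ be a semisimple representation of $\Mod_{g,n}$ with $N_aN_{a'}=0$ for all disjoint or equal nonseparating curves. Then $W$ is a sum of copies of $H_1(\Sigma_g,\Q)$ and of the trivial representation.
\end{proposition}

\begin{proof}
Every curve in (G1) other than $b_1$ is disjoint from or equal to $a_1$. So $\im N_{a_1}\cap\im N_{b_1}$ is fixed by all the generators, and is therefore zero. All pairs of curves meeting once are equivalent under $\Mod_{g,n}$, so Lemma \ref{lem:tree} applies to the curves of (G1). The image under \eqref{eq:iota} of the radical tensored with $E$ is invariant, hence zero. The quotient of $\Q^r$ by the radical is $H_1(\Sigma_g,\Q)$. Thus $\sum\im N_i$ is a quotient of $H_1(\Sigma_g,\Q)\otimes E$, and the group acts trivially on $W/\sum\im N_i$.
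\end{proof}

\subsection{The structure on a split block}
For a split block $R$, write $W^R$ for the vectors fixed by $\Mod(R)$, and $W_R$ for the span of the $fw-w$ with $f\in\Mod(R)$.

\begin{proposition}\label{prop:local}
Suppose $g\geq 4\kappa+2$. Let $W$ be quadratic and let $R$ be a split block of genus two. Then $W=W_R\oplus W^R$, and $W_R\simeq H_1(R,\Q)\otimes E$ for a trivial representation $E$ of $\Mod(R)$.
\end{proposition}

\begin{proof}
For a split handle $h$ containing curves $a,b$ that meet once, put $F_h=\im N_a\cap\im N_b$. It is fixed pointwise by $\Mod(h)$, so it depends only on $h$. Let $h'$ be a disjoint split handle, and join the two into a split block of genus two. Choose the generators (G2) of this block with $c_1=a$ and $c_2=b$. All the others are disjoint from $a$, so all the generators fix $F_h$ pointwise. Some product of them takes $h$ to $h'$, and hence $F_h=F_{h'}$. By Lemma \ref{lem:connected}, $F_h$ is independent of $h$. It is therefore fixed by $\Gamma^+$, and so it is zero.

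We may now apply Lemma \ref{lem:tree} to the generators $c_0,\dots,c_4$ of $\Mod(R)$. The radical of $\Q^5$ is spanned by a vector $z$ supported on $c_0,c_1,c_3$, and the quotient by it is $H_1(R,\Q)$. Put $F_R=\iota(z\otimes E)$. Since $W_R/F_R$ has no invariants, $F_R=W_R\cap W^R$ depends only on $R$.

Let $R'$ be a disjoint split block of genus two, and join the two into a split block of genus four. Extend $c_0,\dots,c_4$ to generators $c_0,\dots,c_8$ as in (G2). The new curves are disjoint from $c_0,c_1,c_3$, and
\[ F_R\subset\im N_{c_0}+\im N_{c_1}+\im N_{c_3}. \]
So all nine twists fix $F_R$ pointwise, and $F_R=F_{R'}$. By Lemma \ref{lem:connected} with $k=2$, the space $F_R$ is independent of $R$. Every split curve lies in a split block of genus two. Hence $F_R$ is fixed by $\Gamma^+$, and is zero.

Thus $W_R$ is a quotient of $H_1(R,\Q)\otimes E$. The quotient map is an isomorphism, since $H_1(R,\Q)$ is absolutely irreducible and each $\iota_i$ is injective. The same result for the dual of $W$ shows that $W^R$ has codimension $4\dim E$. Therefore $W=W_R\oplus W^R$.
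\end{proof}

\begin{corollary}\label{cor:unipotent}
Let $g$ and $W$ be as in Proposition \ref{prop:local}, and let $h$ be a split handle containing curves $a,b$ that meet once. Then
\[ W=\im N_a\oplus W^h\oplus\im N_b,\qquad \ker N_a=\im N_a\oplus W^h, \]
and $\Pi_a$ acts trivially on $W/\ker N_a$ and on $\ker N_a/\im N_a$.
\end{corollary}

\begin{proof}
The decompositions follow by placing $h$ in a split block of genus two. The last assertion can be checked on the generators of Lemma \ref{lem:push}. By Proposition \ref{prop:local}, it is enough to check it on the homology of the block containing $a,c,c'$. There it holds because $[c']=[c]\pm[a]$ for suitable orientations.
\end{proof}

\subsection{Proof of Theorem \ref{thm:quadratic}}
Fix a split handle $h$ with curves $a,b$ meeting once. Choose a disjoint split handle $h'$, and a split block $R$ of genus two containing both. Let $\Gamma_h^+$ be generated by the mapping class groups of the split handles disjoint from $h$.

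\emph{Step 1: $\Gamma^+$ is generated by $\Gamma_h^+$ and $\Mod(R)$.}
By Lemma \ref{lem:connected} applied in $S-h$, the group $\Gamma_h^+$ is transitive on the neighbors of $h$ in the graph of split handles. An element of $\Mod(R)$ takes $h$ to its neighbor $h'$. The graph is connected, so the group generated is transitive on all split handles. It contains $\Mod(h)$, and so it contains the twist about every split curve.

\emph{Step 2: a map from the homology of the cover.}
Let $V$ be quadratic and let $v\in\im N_b$. By Corollary \ref{cor:unipotent}, the formula
\[ p\longmapsto pv-v\ \in\ \ker N_a/\im N_a\simeq V^h \]
defines a homomorphism on $\Pi_a$. It vanishes on $T_a$, so it gives a linear map
\[ u_v:H_1(K_a,\Q)\longrightarrow V^h. \]
The group $\Gamma_h^+$ fixes $v$. An element $f$ of it conjugates the push along $\gamma$ to the push along $f(\gamma)$. Hence $u_v$ is $\Gamma_h^+$-equivariant.

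Consider the case $V=M$, with $v$ the class of a lift $\tilde b$ of $b$. Then $\ker N_a/\im N_a$ is the homology of the closed surface obtained by surgering $\Sigma_{g'}$ along all lifts of $a$. This is the cover of $S_a$ with its punctures and boundary circles filled in. Modulo lifts of $a$, the push along $\gamma$ adds to $\tilde b$, up to sign, the lift of $\gamma$ starting at the foot that $\tilde b$ crosses. So $\pm u_{\tilde b}$ is the map on homology induced by filling in. It is surjective, and its kernel is spanned by peripheral classes. The generators of $\Gamma^+_h$ lift to multitwists, so $\Gamma_h^+$ fixes this kernel pointwise.

Since $\Pi_a\subset\Gamma^+$, the surjectivity of $u_{\tilde b}$ shows that $M$ is spanned by vectors $fm-m$ with $f\in\Gamma^+$. Hence $M^{\Gamma^+}=0$.

\emph{Step 3: an invariant subspace.}
Let $W$ be a nontrivial irreducible quadratic representation. The twists about split curves are all conjugate in $\Gamma^+$ by Lemma \ref{lem:connected}, so there is a nonzero $w\in N_bW$. Put
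\[ V=M\oplus W,\qquad v=(\tilde b,w),\qquad U=\im u_v. \]
Write $V=(H_1(R,\Q)\otimes E)\oplus V^R$, so that $V^h=(H_1(h',\Q)\otimes E)\oplus V^R$. Since $U$ is stable under $\Mod(h')$, there are subspaces $E_0\subset E$ and $U_0\subset V^R$ with $U=(H_1(h',\Q)\otimes E_0)\oplus U_0$. Define
\[ L=(H_1(R,\Q)\otimes E_0)\oplus U_0=(H_1(h,\Q)\otimes E_0)\oplus U. \]
The first expression shows that $L$ is stable under $\Mod(R)$. The second shows that it is stable under $\Gamma_h^+$, which preserves $U$ and fixes $V_h=\im N_a\oplus\im N_b$ pointwise. By Step 1, $L$ is stable under $\Gamma^+$.

\emph{Step 4: $L$ is a graph.}
Write $v=[b]\otimes\varepsilon$. If $\gamma$ is an elementary loop in $R$ around a curve $c\subset h'$, then $u_v(\gamma)=\pm[c]\otimes\varepsilon$. So $\varepsilon\in E_0$ and $v\in L$. In particular $L$ surjects onto $W$.

Next, $L\cap V^h=U$, and so
\[ L\cap(0\oplus W^h)=u_v(\ker u_{\tilde b}). \]
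By Step 2, $\Mod(h')$ acts trivially on this space. It acts nontrivially on $W_{h'}\subset W^h$, so $L$ does not contain $0\oplus W$. As $W$ is irreducible, $L\cap(0\oplus W)=0$, and $L$ embeds in $M$. Thus $W$ is a subquotient of the semisimple representation $M$. \qed

\section{Proof of Theorem \ref{thm:covers}: semistable families}\label{sec:covers}

It remains to understand the representations on which $\Gamma^+$ acts trivially.

\begin{proposition}\label{prop:abelian}
If $g\geq 6\kappa+3n+6$, then $\Gamma/\Gamma^+$ is virtually abelian.
\end{proposition}

We assume this bound on $g$ until the proposition is proved. Call a subsurface $R\subset S$ \emph{full} if $\Gamma\cap\Mod(R)$ has image of finite index in $\Gamma/\Gamma^+$.

\subsection{Full subsurfaces}

\begin{lemma}\label{lem:slide}
Let $a$ be a split curve, and let $R,R'\subset S-a$ be isotopic in $S_a$. If $R$ is full, so is $R'$.
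\end{lemma}

\begin{proof}
The isotopy carries a mapping class $f$ of $R$ to a mapping class $f'$ of $R'$. The two agree after capping $a^+$, so $f^{-1}f'\in P_a$. For $f$ in a finite index subgroup both lie in $\Gamma$, and then $f^{-1}f'\in\Pi_a\subset\Gamma^+$.
\end{proof}

\begin{lemma}\label{lem:strip}
There is a split block of genus $g-2\kappa-1$ whose complement is full.
\end{lemma}

\begin{proof}
Suppose $C$ is empty or a split block, and that its complement $R$ is full and has genus at least $2\kappa+2$. We enlarge $C$ by one handle. Choose a split handle $h\subset R$. By Lemma \ref{lem:connected}, $\Gamma^+\cap\Mod(R)$ is transitive on the split handles of $R$. The stabilizer of $h$ in $\Mod(R)$ is $\Mod(h)\cdot\Mod(R-h)$, so $R-h$ is full. If $C$ is empty, we take $h$ as the new block.

Otherwise join $h$ to $C$ by an arc, obtaining a split block with complement $R'$. The group $\Mod(R-h)$ is generated by $\Mod(R')$ and the normal subgroup of maps pushing $h$ around framed loops. The pushes around loops with trivial monodromy have finite index in that subgroup, and lie in $\Gamma$. It suffices to show that they lie in $\Gamma^+$.

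Let $a\subset h$ be nonseparating. After capping $a^+$, such a push becomes a push of $a^-$ around the same loop. It is therefore the product of a push of $a^-$ and a push of $a^+$. The first factor lies in $\Gamma$, hence so does the second. By Lemma \ref{lem:push} both lie in $\Gamma^+$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:abelian}}
Put $m=2\kappa+n+2$, so that $g\geq 3m$.

\emph{Step 1: there is a full block $B$ of genus $m$, over which the cover is connected, disjoint from a split block of genus $2m$.}
Let $R_0$ be the complement of the block in Lemma \ref{lem:strip}, with small disks around the $n+1$ punctures of $S$ removed. It is full and has genus $2\kappa+1$, and the cover is connected over it. Inside the split block choose $n+1$ handles and a block $C$ of genus $2m$, all disjoint.

For each puncture, take a nonseparating curve in one of the $n+1$ handles, and slide one of its feet across $R_0$ into the disk around that puncture. Equivalently, we isotope $R_0$ in the capped surface. By Lemma \ref{lem:slide}, the resulting subsurface $R_1$ is full, and the cover is still connected over it. Each punctured disk is now joined to the outside of $R_1$ by a tube, so the complement of $R_1\cup C$ is connected. Join the $n+2$ boundary components of $R_1$ by $n+1$ arcs in this complement. A neighborhood of the result is the required block $B$.

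\emph{Step 2: we may assume that $C$ contains a copy of $B$ with the same cover.}
The product $B\times[0,1]$ is a handlebody of genus $2m$, and the cover of $B$ pulls back to it. Its boundary, with a disk in $\partial B\times[0,1]$ removed, is a block of genus $2m$ containing a copy $B'$ of $B$. Identify this block with $C$. We obtain a second cover of $C$, which is trivial over a system of meridians $a_1,\dots,a_{2m}$ cutting $C$ into a planar surface. It therefore differs from the trivial cover only by its gluings along the $a_j$.

Fix an arc from $C$ to $B$. Push $a_j^+$ through the planar surface, along the arc, around a loop in $B$, and back. Since $\pi_1(B)$ surjects onto $H$, this changes the gluing along $a_j$ by any prescribed element, and changes nothing else. By Lemma \ref{lem:slide}, $B$ remains full for the new cover. The curves $a_j$ remain split, and $\Gamma$ and $\Gamma^+$ are replaced by conjugates.

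After $2m$ such steps the cover of $C$ is the second one. We may also conjugate all the gluings by any element of $H$. So we can arrange that, for an arc joining $B$ to $B'$, the homomorphisms from $\pi_1(B)$ and $\pi_1(B')$ to $H$ agree.

\emph{Step 3: exchanging the copies.}
The block formed from $B$, $B'$ and the arc has fundamental group $\pi_1(B)*\pi_1(B')$. Write $u\mapsto u'$ for the identification of the factors, and $d$ for the boundary word of $B$, with conventions such that the boundary word of the whole block is $dd'$. The half twist exchanging $B$ and $B'$, and a twist about $\partial B$, act by
\[ \beta(u)=du'd^{-1},\quad\beta(u')=u,\qquad\qquad\tau(u)=d^{-1}ud,\quad\tau(u')=u'. \]
Since $\varphi(u)=\varphi(u')$, we find $\varphi\circ\beta\tau=\varphi$. So $\beta\tau$ lies in $\Gamma$ and takes $B'$ to $B$. Hence $B'$ is full as well. The images of $\Gamma\cap\Mod(B)$ and $\Gamma\cap\Mod(B')$ in $\Gamma/\Gamma^+$ commute and have finite index. Their intersection is abelian of finite index. \qed

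\begin{proof}[Proof of Theorem \ref{thm:covers}]
Let $W=H_1(A,\Q)$. The twists about split curves are conjugate, so all act unipotently on $W$. By Lemma \ref{lem:square}, $W$ is quadratic. Part (1) now follows from Theorem \ref{thm:quadratic} and Lemma \ref{lem:hodge}.

For (2), the monodromy of $A_2$ factors through $\Gamma/\Gamma^+$. By Proposition \ref{prop:abelian} its connected monodromy group is abelian. That group is also semisimple, so it is trivial. By the theorem of the fixed part, $A_2$ is isotrivial.
\end{proof}

\section{Proofs of Theorems \ref{thm:integral} and \ref{thm:integral-covers}: families over the integers}\label{sec:integral}

\begin{lemma}\label{lem:abhyankar}
Let $\mathscr Y$ be a Deligne--Mumford stack smooth over $\Z$, and $D$ a relative normal crossings divisor. Let $D_0$ be an irreducible component of $D$ surjecting onto $\operatorname{Spec}\Z$. For any abelian scheme $A$ over $\mathscr Y-D$, the local monodromy $T$ of $H_1(A_\C,\Q)$ around any component of $D_{0,\C}$ is unipotent.
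\end{lemma}

\begin{proof}
The eigenvalues of $T$ are roots of unity. Fix primes $p\neq\ell$. Let $\mathscr O$ be the strict henselization of $\mathscr Y$ at a point of $D_0$ in characteristic $p$. For each $k$, the scheme $A[\ell^k]$ is finite \'etale over $\operatorname{Spec}\mathscr O-D$. It is tamely ramified along $D$, because the generic points of $D$ have characteristic zero. By Abhyankar's lemma \cite[XIII, 5.2--5.3]{SGA1}, the tame fundamental group of $\operatorname{Spec}\mathscr O-D$ is a power of $\prod_{q\neq p}\Z_q(1)$.

Thus the order of $T$ on $A[\ell^k]$ is prime to $p$ for every $k$. It follows that the eigenvalues of $T$ have order prime to $p$. Since $p$ was arbitrary, they all equal $1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:integral}]
Let $A$ be an abelian scheme over $\sM=\sM_{g,n,\Z}$. Apply Lemma \ref{lem:abhyankar} to the stack of stable curves and the divisor of irreducible nodal curves. We find that nonseparating twists act unipotently on $W=H_1(A_\C,\Q)$. By Lemma \ref{lem:square} and Proposition \ref{prop:trivial}, $W$ is a sum of copies of $H_1(\Sigma_g,\Q)$ and of the trivial representation. By Lemma \ref{lem:hodge} with $\Gamma^+=\Mod_{g,n}$, we have
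\[ \Lambda:=\Hom(\sJ_{\overline\Q},A_{\overline\Q})=\Hom_{\Mod_{g,n}}\bigl(H_1(\Sigma_g,\Z),H_1(A_\C,\Z)\bigr). \]

For each prime $p$, choose a point $y$ of $\sM$ over the maximal unramified extension of $\Z_p$. For $\ell\neq p$, inertia at $p$ acts trivially on the $\ell$-adic Tate modules of $\sJ_y$ and $A_y$. An element of $\Lambda$ is determined by its effect on these, so the Galois action on $\Lambda$ is unramified at every prime. This action has finite image, so it is trivial by Minkowski's theorem. The evaluation map
\[ e:\sJ_\Q\otimes\Lambda\longrightarrow A_\Q \]
is therefore defined over $\sM_\Q$. It has finite kernel.

The cokernel of $e$ is an abelian scheme with trivial geometric monodromy, so it is constant over $\overline\Q$. Homomorphisms of constant abelian schemes over $\sM_{\overline\Q}$ are constant. By Galois descent, the cokernel is thus pulled back from an abelian variety $B$ over $\Q$. Evaluating at the points $y$ shows that the $\ell$-adic Tate module of $B$ is unramified at all $p\neq\ell$. Hence $B$ has good reduction everywhere, and $B=0$ by \cite{Fontaine, Abrashkin}. So $e$ is an isogeny.

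The group $\Sp_{2g}(\Z)$ spans the ring $\End(H_1(\Sigma_g,\Z))$, so $H_1(A_\C,\Z)$ is a module over this matrix ring. By Morita equivalence it equals $H_1(\Sigma_g,\Z)\otimes\Lambda$, and $e$ is an isomorphism. Over a normal base, homomorphisms of abelian schemes extend uniquely from the generic fiber \cite[I.2.7]{FC}. So $e$ and its inverse extend over $\sM$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:maps}]
We have $\End(\sJ)=\Z$, so principal polarizations on $\sJ\otimes\Lambda$ correspond to positive definite unimodular symmetric forms on $\Lambda$. This gives (1).

For (2), the Jacobian of the given family is $\sJ\otimes\Lambda$ for such a lattice. By Torelli's theorem it suffices to show that $\Lambda$ has rank one. Restrict to a complex disk transverse to the divisor of irreducible nodal curves. The monodromy is unipotent, and its monodromy pairing is $\Lambda$. Our family thus has a regular semistable model over the disk. By the Picard--Lefschetz formula, $\Lambda$ is the cycle lattice of the dual graph of the special fiber.

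The determinant of a cycle lattice is the number of spanning trees. So the graph is a tree with loops attached, and $\Lambda$ is an orthogonal sum of copies of $\Z$. The polarized Jacobian of a smooth curve is indecomposable, so there is only one copy.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:integral-covers}]
Let $\mathscr Y$ be the stack over $\Z$ of stable one-pointed curves of genus $g$ with an \'etale $H$-torsor trivialized at the marked point. It is algebraic by \cite{Olsson}. \'Etale covers deform uniquely, so $\mathscr Y$ is \'etale over $\overline{\sM}_{g,1,\Z}$. Its singular curves therefore form a relative normal crossings divisor.

Let $a_1,\dots,a_g$ be the meridians of the handlebody, numbered so that the generators dual to $a_2,\dots,a_g$ generate $H$. Then $a_1$ is split. Pinching all the $a_i$ gives a rational curve with $g$ nodes, and $\varphi$ comes from a cover of its dual graph. Gluing pairs of points and pulling back this cover of graphs defines a morphism $\sM_{0,2g+1,\Z}\to\mathscr Y$.

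Let $D_0$ be the boundary component of $\mathscr Y$ reached from $\sM_\varphi$ by pinching $a_1$. It is closed and contains the image of the generic fiber of this morphism. So it contains the whole image, and surjects onto $\operatorname{Spec}\Z$. Apply Lemma \ref{lem:abhyankar} to the connected component of $\mathscr Y$ containing $D_0$. It shows that $A$ is semistable along the split divisor, and Theorem \ref{thm:covers} finishes the proof.
\end{proof}

\section{Questions}

\subsection{Removing semistability}
The main problem left open is the following form of McMullen's question.

\begin{question}
Is there a $g_0$ with the following property? For $g\geq g_0$, every abelian scheme without isotrivial factors over a finite \'etale cover of $\sM_{g,\C}$ becomes, after a further finite \'etale base change and pullback to some $\sM_\varphi$, an isogeny factor of a power of $\sJ_\varphi$.
\end{question}

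Our argument does not apply here, because the cover one hopes to find may have no split curves at all.

\subsection{Higher weight}
The proof of Lemma \ref{lem:abhyankar} applies to the cohomology of any smooth proper family. Our use of weight one enters through Lemma \ref{lem:square}.

\begin{question}
Let $g$ be large and let $f:X\to\sM_{g,\Z}$ be smooth and proper, of any relative dimension. Does the monodromy of $R^if_*\Q$ always factor through $\Sp_{2g}(\Z)$?
\end{question}

\end{document}
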